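\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{alg}{Algorithm}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{{\rm E}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\one}{\mathbf{1}}

\title{Approximating the influence of an arbitrary Boolean function\\ from its noise sensitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The noise sensitivity and the total influence of a Boolean function satisfy $\NS_t[f]\le t\cdot I[f]$. We prove a converse. For every noise rate $t$ and every fixed $\eta>0$, one can change $f$ on an $O(\NS_t[f]/\sqrt t)$ fraction of its inputs and obtain a Boolean function of total influence at most $(1+\eta)\NS_t[f]/t$. This holds in every finite product space, and both the constant $1$ and the factor $\sqrt t$ are optimal.

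The result strengthens Bourgain's noise sensitivity theorem, and it reduces the junta size in that theorem from $2^{O(1/t)}$ to the optimal $2^{O(1/\sqrt t)}$. It also shows that total influence can be tested with a number of queries that does not depend on the dimension: $O(K/\eps^2)$ non-adaptive queries distinguish functions of influence at most $K$ from functions that are $\eps$-far from having influence at most $(1+\eta)K$. We prove that $\Omega(\sqrt K/\log K)$ queries are necessary.
\end{abstract}

\noindent{\bf Keywords:} total influence, noise sensitivity, property testing, junta theorems, optimal transport.

\section{Introduction}

The {\em total influence} $I[f]$ of a function $f:\cube\to\{0,1\}$ is the expected number of coordinates $i$ for which $f(x)\ne f(x^{\oplus i})$. Here $x$ is uniform and $x^{\oplus i}$ is its neighbor in direction $i$. Since the works of Ben-Or and Linial~\cite{BL} and of Kahn, Kalai and Linial~\cite{KKL}, bounds on this quantity have been a standard tool in learning, hardness of approximation and the study of threshold phenomena (see~\cite{OD}).

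Ron, Rubinfeld, Safra and Weinstein~\cite{RRSW} asked how many queries it takes to approximate $I[f]$. Sampling edges takes about $n/I[f]$ queries. For monotone functions they saved a factor of roughly $\sqrt n$ by comparing the two ends of a random walk, and for general functions they proved that no saving is possible. Their hard functions, however, hide their influence on a vanishing fraction of the cube. This leaves open the property testing version of the question, in which we may ignore influence that a small change to $f$ would remove.

The continuous analogue of this version is well understood. Following Kearns and Ron~\cite{KR} and Balcan et al.~\cite{BBBY} in dimension one, Kothari, Nayyeri, O'Donnell and Wu~\cite{KNOW} and Neeman~\cite{Nee} showed that surface area can be tested in any dimension by estimating noise sensitivity. Their proofs smooth the function, bound the Euclidean norm of the gradient, and take a level set. On the cube, the influence of the level sets is governed by the $\ell_1$ norm of the gradient, which can be $\sqrt n$ times larger.

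On the cube, the main structural result on noise stable functions is Bourgain's theorem~\cite{Bou}, a basic tool in inapproximability and metric embeddings (e.g.,~\cite{KN}). Let $\NS_t[f]$ be the probability that $f$ changes when each bit is flipped with probability $t$. In the sharp form due to Kindler, Kirshner and O'Donnell~\cite{KKO}, the theorem says that if $\NS_t[f]\le\eps\sqrt t$, then $f$ is $O(\eps)$-close to a function of $2^{O(1/t)}\poly(1/\eps)$ variables. Smaller juntas are known for halfspaces~\cite{DJSTW}, and under a bound on a fractional moment of the sensitivity~\cite{EKLM}. For general $f$, the bound that Bourgain's theorem gives on the {\em influence} of the approximating function is exponential in $1/t$, and we know of no earlier polynomial bound.

\subsection{Our results and techniques}

Our main result (Theorem~\ref{main.thm}) is that for every Boolean function $f$ there is a Boolean function $g$ with
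\[
I[g]\le(1+\eta)\cdot\frac{\NS_t[f]}{t}
\qquad\mbox{and}\qquad
\dist(f,g)\le\poly(1/\eta)\cdot\frac{\NS_t[f]}{\sqrt t}\;.
\]
The same constants work in every finite product space, and in particular in the $p$-biased cube for all $p$. We draw three consequences from the theorem and its proof.

First, for fixed $\eta$, one can distinguish $I[f]\le K$ from $f$ being $\eps$-far from influence $(1+\eta)K$ with $O(K/\eps^2)$ queries (Theorem~\ref{alg.thm}). Using edge sampling when $K>\sqrt n$, we get that for fixed $\eps$ and $\eta$, $O(\sqrt n)$ queries suffice for every $K\ge1$, with no monotonicity assumption.

Second, the junta in Bourgain's noise sensitivity theorem can be taken to have $2^{O(1/\sqrt t)}$ variables, which is optimal (Corollary~\ref{junta.cor}).

Third, a Boolean function whose Fourier weight above degree $k$ is $o(1/(\sqrt k\log k))$ is $o(1)$-close to a Boolean function of influence at most $(1+o(1))k$ (Theorem~\ref{tail.thm}).

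We also prove a lower bound of $\Omega(\sqrt K/\log K)$ queries for the testing problem (Theorem~\ref{lb.thm}). We do not close the quadratic gap between the two query bounds, and we have not optimized the dependence on $\eta$.

To see what the proof has to do, consider a threshold function on very many variables that equals $1$ on a small fraction of the cube. Its noise sensitivity is small and its influence is huge. Smoothing and rounding give back a threshold function, whereas the right choice is $g=0$. In a general function, boundaries of this kind are mixed with boundaries that must be kept, and the same variable can take part in both.

We therefore choose $g$ globally, as a minimum cut: it minimizes $I[g]+\Lambda\cdot\dist(f,g)$ for $\Lambda$ of order $1/\sqrt t$. The dual object is a flow from $f^{-1}(1)$ to $f^{-1}(0)$, and the edge capacities bound the flow at each vertex in the $\ell_\infty$ norm. We need to bound it in the $\ell_2$ norm as well. We first show that the maximum flow of least energy satisfies such a bound on average. An average bound is not enough, because the energy could be concentrated on the thin layer where $f$ changes its value. So we turn the flow into a motion of particles in the solid cube $[-1,1]^n$, and use optimal transport to straighten their paths. A particle that moves on a straight line at constant speed cannot hurry through the thin layer, and optimality prevents the particles from crowding into it. This bounds the value of the flow in terms of the noise sensitivity. The proof does not use hypercontractivity.

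Several of the ingredients come from earlier work. The average bound is a nonlinear, discrete form of Bochner's inequality. The motion of the particles is Moser's construction~\cite{Mos}. The bound on crowding is McCann's displacement convexity~\cite{McC}, adapted to a cost of the type studied by Gangbo and McCann~\cite{GM}. Passing from an $L^2$ bound to an isoperimetric one by convexity is in the spirit of Milman~\cite{Mil}. Flows appear in hypercube isoperimetry in~\cite{CS}, transport to the solid cube is used in~\cite{Aug}, and charging an edge to one of its endpoints is as in~\cite{KMS}. The algorithm itself is the noise sensitivity test of~\cite{BBBY,KNOW}.

\section{Preliminaries}

Let $(\Omega,\mu)=\prod_{i=1}^n(\Omega_i,\mu_i)$ be a product of finite probability spaces of full support. Boolean functions take values in $\{0,1\}$, and $\dist(f,g)=\Pr_{x\sim\mu}[f(x)\ne g(x)]$. Let $x^{(i)}$ be $x$ with its $i$th coordinate redrawn from $\mu_i$. For $0<t\le1/2$, a {\em $t$-noisy pair} $(x,y)$ is obtained by drawing $x\sim\mu$ and then redrawing each coordinate independently with probability $2t$. We define
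\[
I[f]=2\sum_{i=1}^n\Pr[f(x)\ne f(x^{(i)})],\qquad
\NS_t[f]=\Pr[f(x)\ne f(y)],\qquad
I_\eps[f]=\min_{g:\,\dist(f,g)\le\eps}I[g].
\]
By {\em the cube} we mean $\cube$ with the uniform measure. There these definitions agree with those in the introduction.

On the cube, $I[f]=4\sum_S|S|\hat f(S)^2$ and $\NS_t[f]=2\sum_S(1-(1-2t)^{|S|})\hat f(S)^2$. The same formulas hold in any product space with the Efron--Stein weights in place of $\hat f(S)^2$~\cite[Chapter 8]{OD}. They imply that for $0<t\le t'\le1/2$,
\begin{equation}\label{mono.eq}
4\Var[f]\;\le\;\NS_{t'}[f]/t'\;\le\;\NS_t[f]/t\;\le\;I[f].
\end{equation}

For a real function $h$ on the cube, let $D_ih(x)=h(x^{i\to1})-h(x^{i\to-1})$ and $Dh=(D_1h,\dots,D_nh)$. Let $N_tf(x)=\E[f(y)\mid x]$ for a $t$-noisy pair. If $f$ is Boolean, then at every point
\begin{equation}\label{bessel.eq}
\|DN_tf\|^2\;\le\;\frac{(1-2t)^2}{t(1-t)}\cdot N_tf\,(1-N_tf).
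\end{equation}
To see this, fix $x$, let $e_i$ indicate that $y_i\ne x_i$, and put $d_i=\E[f(y)\mid e_i=1]-\E[f(y)\mid e_i=0]$. Then $|D_iN_tf(x)|=(1-2t)|d_i|$. Bessel's inequality for the orthonormal variables $(e_i-t)/\sqrt{t(1-t)}$ gives $t(1-t)\sum_id_i^2\le\Var[f(y)]$.

In Sections~\ref{junta.sec} and~\ref{lb.sec} we use Friedgut's theorem~\cite{Fri}: for $0<\eps\le1$, every Boolean function $g$ on the cube is $\eps$-close to a function of $2^{O(I[g]/\eps)}$ variables.

\smallskip\noindent{\bf Notations.} The norms $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are the $\ell_2$, $\ell_1$ and $\ell_\infty$ norms on $\R^n$. We write $Q=[-1,1]^n$, and $\lambda$ for the uniform probability measure on $Q$. Densities on $Q$ are relative to $\lambda$. From here on, all implied constants are absolute.

\section{The Algorithm}

The algorithm estimates $\NS_t[f]/t$ at a single noise rate $t$, of order $(\eps/K)^2$, and compares the estimate with $K$. It appears in Figure~\ref{alg.fig}, where $C$ is the constant of Theorem~\ref{main.thm} below.

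\begin{figure}[htb]
\centerline{\fbox{\begin{minipage}{6in}
\begin{alg}\label{inf.alg}
{\bf Testing the influence (given $K,\eps,\eta,\delta$ and oracle access to $f$)}\rm
\begin{enumerate}
\item Let $\gamma=\eta/4$, \ $t=\left(\frac{\eps\gamma^{7/2}}{2CK}\right)^2$, \ and $M=\left\lceil\frac{3\ln(1/\delta)}{\gamma^2tK}\right\rceil$.
\item Draw $M$ independent $t$-noisy pairs, and query $f$ on both points of each pair.
\item Accept if $f$ differs on at most $(1+\gamma)tKM$ of the pairs. Otherwise reject.
\end{enumerate}
\end{alg}
\end{minipage}}}
\caption{\small The test.}\label{alg.fig}
\end{figure}

\begin{thm}\label{alg.thm}
Let $f$ be a Boolean function on a finite product space, let $K\ge1$, and let $\eps,\eta,\delta\in(0,1/2]$. If $I[f]\le K$, then Algorithm~\ref{inf.alg} accepts with probability at least $1-\delta$. If $I_\eps[f]>(1+\eta)K$, then it rejects with probability at least $1-\delta$. It makes $O\left(\frac{K\log(1/\delta)}{\eps^2\eta^9}\right)$ non-adaptive queries.
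\end{thm}

The rejection guarantee rests on our main theorem.

\begin{thm}\label{main.thm}
There is an absolute constant $C\ge1$ with the following property. For every Boolean function $f$ on a finite product space, every $0<t\le1/4$ and every $0<\eta\le1$, there is a Boolean function $g$ such that
\[
I[g]\le(1+\eta)\frac{\NS_t[f]}{t}
\qquad\mbox{and}\qquad
\dist(f,g)\le\frac{C}{\eta^{7/2}}\cdot\frac{\NS_t[f]}{\sqrt t}\;.
\]
\end{thm}

We obtain both inequalities by bounding one quantity.

\begin{definition}
For $\Lambda>0$, let $V_\Lambda[f]=\min_g\left(I[g]+\Lambda\cdot\dist(f,g)\right)$, where $g$ ranges over Boolean functions.

A {\em flow} assigns a number $v(x,x')=-v(x',x)\in[-1,1]$ to every pair of points that differ in at most one coordinate. Its {\em divergence} and its {\em energy} are
\[
\dv v(x)=4\sum_i\E[v(x,x^{(i)})\mid x]
\qquad\mbox{and}\qquad
{\cal E}(v)=\sum_i\E[v(x,x^{(i)})^2].
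\]
\end{definition}

The pair $(x,x^{(i)})$ is exchangeable, so every real function $g$ satisfies
\begin{equation}\label{parts.eq}
\E[g\cdot\dv v]=2\sum_i\E\left[(g(x)-g(x^{(i)}))\,v(x,x^{(i)})\right].
\end{equation}
In particular $\E[\dv v]=0$, and $\E[g\cdot\dv v]\le I[g]$ when $g$ is Boolean.

\begin{lemma}\label{flow.lem}
Let $f$ be a Boolean function on a finite product space and let $V=V_\Lambda[f]$. There is a flow $v$, with divergence $\phi$, such that $|\phi|\le\Lambda$ everywhere and
\[
\E[f\phi]=V,\qquad \E[\phi^2]\le2\Lambda V,\qquad {\cal E}(v)\le\Lambda V/2.
\]
\end{lemma}

\begin{proof}
Join every two points $x,x'$ that differ exactly in coordinate $i$ by an undirected edge of capacity $4\mu(x)\mu_i(x'_i)$. Join each $x$ by an edge of capacity $\Lambda\mu(x)$ to a source if $f(x)=1$, and to a sink if $f(x)=0$. The cut that has $g^{-1}(1)$ on the side of the source has capacity $I[g]+\Lambda\cdot\dist(f,g)$. Take a maximum flow in this network, and divide the net flow on each edge $\{x,x'\}$ by its capacity. By the max-flow min-cut theorem we obtain a flow whose divergence $\phi$ lies in $[0,\Lambda]$ on $f^{-1}(1)$, lies in $[-\Lambda,0]$ on $f^{-1}(0)$, and satisfies $\E[f\phi]=V$. Hence $\E|\phi|=2V$ and $\E[\phi^2]\le2\Lambda V$.

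Let $v$ have the least energy among the flows with divergence $\phi$. This is a convex quadratic program with linear constraints. So there is a Lagrange multiplier $u:\Omega\to\R$ such that $v$ minimizes ${\cal E}(v)-\E[u\cdot\dv v]$ over all flows. By Equation~(\ref{parts.eq}) this minimization is separate for each edge, and it gives
\[
v(x,x')=F(u(x)-u(x')),\qquad\mbox{where } F(r)=\max(-1,\min(1,r)).
\]
Put $\phi_i(x)=\E[v(x,x^{(i)})\mid x]$, so that $\phi=4\sum_i\phi_i$.

We claim that $\E[\phi_i\phi_j]\ge0$ for $i\ne j$. Draw two independent values for coordinate $i$, two for coordinate $j$, and one for every other coordinate. Let $u_{00},u_{01},u_{10},u_{11}$ be the values of $u$ at the four resulting points. Averaging over which of the four is $x$, we get
\[
\E[\phi_i\phi_j]=\tfrac14\,\E\Big[\big(F(u_{00}-u_{10})-F(u_{01}-u_{11})\big)\big(F(u_{00}-u_{01})-F(u_{10}-u_{11})\big)\Big].
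\]
In each factor, the first argument of $F$ minus the second equals $u_{00}-u_{01}-u_{10}+u_{11}$. Since $F$ is nondecreasing, the product is nonnegative.

Next we claim that $\E[\phi_i^2]\ge\frac13\E[v(x,x^{(i)})^2]$. Draw three independent values for coordinate $i$ and one for every other coordinate, and let $a,b,c$ be the resulting values of $u$. Put $\Gamma=F(a-b)+F(b-c)+F(c-a)$. When $a\ge b\ge c$ we have
\[
\max\big(F(a-b),F(b-c)\big)\le F(a-c)\le F(a-b)+F(b-c).
\]
Thus $|\Gamma|$ is at most the absolute value of each of its three terms, and by symmetry this holds for every order of $a,b,c$. Since $\E[F(a-b)F(a-c)]=\E[\phi_i^2]$, expanding the square gives
\[
\E[F(a-b)^2]\;\ge\;\E[\Gamma^2]\;=\;3\E[F(a-b)^2]-6\E[\phi_i^2],
\]
which is the claim. Together, the two claims give $\frac{16}3{\cal E}(v)\le\E[\phi^2]\le2\Lambda V$.
\end{proof}

The next lemma straightens paths. It measures displacement after a change of scale $\Psi$, which is applied to each coordinate, but it interpolates in the original scale. Its proof uses Kantorovich duality, Alexandrov's theorem on second derivatives~\cite[Chapters 5 and 14]{Vil}, and the area formula~\cite[Sections 3.1 and 3.2]{Fed}.

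\begin{lemma}\label{straight.lem}
Let $\Psi:\R\to\R$ be smooth with $\Psi'>0$. Let $Y,Y'$ be random points of $Q$ such that $Y$ is uniform, $Y'$ has density at most $R$, and $\|\Psi(Y')-\Psi(Y)\|_\infty\le\tau$ almost surely. Then there is a pair $(Z,Z')$ with the same two marginals such that:
\begin{enumerate}
\item $\|\Psi(Z')-\Psi(Z)\|_\infty\le\tau$ almost surely;
\item $\E\|\Psi(Z')-\Psi(Z)\|^2\le\E\|\Psi(Y')-\Psi(Y)\|^2$;
\item for every $s\in[0,1]$, the point $(1-s)Z+sZ'$ has density at most $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $N\ge1$ let $\ell(r)=\sum_i\big(r_i^2+N\max(0,|r_i|-\tau)^4\big)$. This function is $C^2$, and its Hessian is diagonal with entries at least $2$. Let $(Z,Z')$ minimize $\E\,\ell(\Psi(Z)-\Psi(Z'))$ among pairs with the given marginals. The minimum is at most $\E\|\Psi(Y')-\Psi(Y)\|^2$. Therefore any weak limit point of these pairs, as $N\to\infty$, satisfies Items 1 and 2. Item 3 is preserved under weak limits, so it suffices to prove it for fixed $N$ and $0<s<1$.

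By Kantorovich duality there is a continuous function $\chi$ on $\Psi(Q)$ such that, almost surely, the minimum in
\begin{equation}\label{dual.eq}
\psi(p)=\min_{p'\in\Psi(Q)}\big(\ell(p-p')-\chi(p')\big)
\end{equation}
at $p=\Psi(Z)$ is attained at $p'=\Psi(Z')$. The function $\psi$ is locally semiconcave. By Alexandrov's theorem, at almost every point $\psi$ has a second-order expansion, and $\nabla\psi$ has the corresponding first-order expansion on its domain. Let $p$ be such a point and let $p'$ attain the minimum. The function $\ell(\cdot-p')-\psi$ is minimized at $p$, so
\[
\nabla\psi(p)=\nabla\ell(p-p')
\qquad\mbox{and}\qquad
P=\nabla^2\ell(p-p')-\nabla^2\psi(p)\succeq0.
\]
Thus $p'=p-(\nabla\ell)^{-1}(\nabla\psi(p))$, and this function of $p$ has derivative $(\nabla^2\ell)^{-1}P$.

It follows that $Z'=T(Z)$ for a map $T$ that is defined and differentiable on a Borel set $G\subseteq Q$ of full measure, where $\Psi(T(z))$ attains the minimum at $\Psi(z)$ for all $z\in G$. Moreover $\nabla T=H_1PH_2$ with $H_1,H_2$ positive diagonal matrices. This matrix is similar to $(H_1H_2)^{1/2}P(H_1H_2)^{1/2}$, so its eigenvalues are real and nonnegative.

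The map $T_s(z)=(1-s)z+sT(z)$ is injective on $G$. Suppose that $T_s(z)=T_s(\tilde z)$ with $z\ne\tilde z$, and let $p,\tilde p,p',\tilde p'$ be the images of $z,\tilde z,T(z),T(\tilde z)$ under $\Psi$. In each coordinate, $p_i-\tilde p_i$ and $p'_i-\tilde p'_i$ are both zero or have opposite signs, and the second case occurs at least once. Since $\ell$ is a sum of strictly convex functions of single coordinates,
\[
\ell(p-\tilde p')+\ell(\tilde p-p')<\ell(p-p')+\ell(\tilde p-\tilde p').
\]
This contradicts the minimality of $p'$ and $\tilde p'$ in Equation~(\ref{dual.eq}).

The set $G$ splits into countably many pieces on which $T$ is Lipschitz, so the area formula applies. For a Borel set $E\subseteq G$,
\[
\lambda(E)\le\Pr[Z'\in T(E)]\le R\,\lambda(T(E))\le R\int_E\det\nabla T\,d\lambda .
\]
Hence $\det\nabla T\ge1/R$ almost everywhere. Applying $1-s+sr\ge r^s$ to each eigenvalue $r$, and using $R\ge1$, we get $\det\nabla T_s\ge R^{-s}\ge1/R$. Since $T_s$ is injective, $\lambda(T_s(E))\ge\lambda(E)/R$. For a Borel set $A$, the choice $E=G\cap T_s^{-1}(A)$ gives $\Pr[T_s(Z)\in A]\le R\lambda(A)$.
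\end{proof}

We now come to the main lemma. It bounds $V_\Lambda[f]$ in terms of an arbitrary real-valued approximation $h$ of $f$.

\begin{lemma}\label{main.lem}
Let $f$ be a Boolean function and $h$ a real function on the cube. Let $\Lambda\ge1$ and $0<\eta\le1/40$, and put $B=\{x:|f(x)-h(x)|>\eta\}$. Then
\[
(1-20\eta)V_\Lambda[f]\;\le\;\E\|Dh\|^2+\frac{4\Lambda}{\eta}\,\E\big[\one_B\|Dh\|\big]+\Lambda\Pr[B]+\Lambda\,\NS_{\eta/\Lambda}[f].
\]
\end{lemma}

\begin{proof}
Let $V$, $v$ and $\phi$ be as in Lemma~\ref{flow.lem}. Write $v(x,x^{\oplus i})=x_iv_i(x)$, where $v_i$ does not depend on $x_i$. Then
\begin{equation}\label{cubeflow.eq}
\phi=2\sum_ix_iv_i,\qquad|v_i|\le1,\qquad\sum_i\E[v_i^2]=2{\cal E}(v)\le\Lambda V.
\end{equation}
Set $\kappa=\eta/\Lambda$, $\sigma=4\kappa$ and $\tau=2\kappa/(1-\eta)$. Note that $\tau\le\sigma\le1/10$.

\paragraph{Passing to the solid cube.}
Let $m(r)=\sin(\pi r/(2\sigma))$ for $|r|\le\sigma$, and $m(r)={\rm sign}(r)$ otherwise. Draw $w\in Q$ uniformly. Given $w$, draw $X\in\cube$ with independent coordinates of means $m(w_i)$. Then $X$ is uniform. For a function $u$ on the cube put $\bar u(w)=\E[u(X)\mid w]$, which is a $C^1$ function on $Q$.

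We apply this to $u=\max\big(0,\min\big(1,\frac{h-\eta}{1-2\eta}\big)\big)$, which equals $f$ outside $B$. Two samples $X,X'$ that are independent given $w$ form a $\kappa$-noisy pair, because $\E[m(w_i)^2]=1-\sigma/2=1-2\kappa$. Therefore
\begin{equation}\label{lower.eq}
\E[\bar u\bar\phi]=\E[u(X')\phi(X)]\;\ge\;V-\Lambda\Pr[B]-\Lambda\,\NS_\kappa[f].
\end{equation}
It remains to bound $\E[\bar u\bar\phi]$ from above.

\paragraph{Splitting the gradient of $\bar u$.}
Let $a_i=(D_ih)^2/(1-2\eta)^2$ and $b_i=2|D_ih|\cdot\one_B$. Then
\[
|D_iu(x)|\le a_i(x)+b_i(x)+b_i(x^{\oplus i}).
\]
If an endpoint of the edge is in $B$, this follows from $|D_iu|\le2|D_ih|$. Otherwise $|D_iu|=|D_if|$, and $|D_if|=1$ forces $|D_ih|\ge1-2\eta$.

Put $\zeta_i=m'(w_i)/(1+m(w_i)X_i)$ if $|w_i|<\sigma$, and $\zeta_i=0$ otherwise. We have $\partial_i\bar u=\frac12m'(w_i)\overline{D_iu}$, and $X_i$ takes the value $x_i$ with conditional probability $(1+m(w_i)x_i)/2$. Hence
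\[
|\partial_i\bar u|\le\alpha_i+\beta_i,\qquad\mbox{where }\ 
\alpha_i(w)=\tfrac12m'(w_i)\,\bar a_i(w)\ \mbox{ and }\ \beta_i(w)=\E[b_i(X)\zeta_i\mid w].
\]
The function $\bar a_i$ does not depend on $w_i$, and $\E[m'(w_i)]=1$. Also, by Bayes' rule,
\[
\E[\zeta_i^2\mid X]=\frac12\int_{-\sigma}^{\sigma}\frac{m'(r)^2}{1+m(r)X_i}\,dr
=\frac{\pi^2}{8\sigma^2}\int_{-\sigma}^{\sigma}(1-m(r)X_i)\,dr=\frac{\pi^2}{4\sigma}.
\]
Applying Jensen's inequality to $\beta$, first given $w$ and then given $X$, we obtain
\begin{equation}\label{split.eq}
\E\|\alpha\|_1=\frac{\E\|Dh\|^2}{2(1-2\eta)^2},\qquad
\E\|\beta\|\le\E\Big(\sum_ib_i(X)^2\zeta_i^2\Big)^{1/2}\le\frac{\pi}{\sqrt\sigma}\,\E\big[\one_B\|Dh\|\big].
\end{equation}

\paragraph{Turning the flow into a motion.}
Let $q(r)=\int_r^1m$. Then $0\le q\le1$ on $[-1,1]$, and $q(\pm1)=0$. Define a vector field $\xi$ and densities $\rho_s$ on $Q$ by
\[
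\xi_i(w)=2\kappa\,q(w_i)\,\bar v_i(w),\qquad \rho_s=1+s\kappa\bar\phi\quad(0\le s\le1).
\]
We have $1-\eta\le\rho_s\le1+\eta$. Since $\bar v_i$ does not depend on $w_i$, Equation~(\ref{cubeflow.eq}) gives $\sum_i\partial_i\xi_i=-\kappa\bar\phi=-\partial_s\rho_s$. Start from a uniform point $Y=Y_0$ and solve $\frac{d}{ds}Y_s=\xi(Y_s)/\rho_s(Y_s)$. The velocity field is $C^1$ and tangent to the faces of $Q$, so $Y_s$ stays in $Q$. By the continuity equation that we have just verified, $Y_s$ has density $\rho_s$. Each coordinate moves at speed at most $\tau$. Put $Y'=Y_1$.

Choose a smooth $\Psi$ such that $\Psi(r)=r$ on $[-2\sigma,2\sigma]$, $0<\Psi'\le1$ everywhere, and $\E[\Psi'(w_i)^2]\le3\sigma$. Then $\|\Psi(Y')-\Psi(Y)\|_\infty\le\tau$. By the Cauchy--Schwarz inequality and the independence of $w_i$ and $\bar v_i(w)$,
\[
\E\|\Psi(Y')-\Psi(Y)\|^2
\le\int_0^1\sum_i\E\left[\frac{\Psi'(w_i)^2\,\xi_i(w)^2}{\rho_s(w)}\right]ds
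\le\frac{12\kappa^2\sigma}{1-\eta}\sum_i\E[v_i^2]
\le13\eta\kappa\sigma V.
\]

\paragraph{Integrating along straight lines.}
Let $(Z,Z')$ be given by Lemma~\ref{straight.lem} with $R=1+\eta$. Put $Z_s=(1-s)Z+sZ'$ and $\Delta=\Psi(Z')-\Psi(Z)$. By Markov's inequality,
\[
\Pr[\|\Delta\|^2>\sigma]\le13\eta\kappa V.
\]
Suppose that $\partial_i\bar u(Z_s)\ne0$. Then the $i$th coordinate of $Z_s$ lies in $[-\sigma,\sigma]$, and so it lies between $\Psi(Z_i)$ and $\Psi(Z'_i)$. Since $|\Delta_i|\le\tau\le\sigma$, both of these numbers are in $[-2\sigma,2\sigma]$, and hence $Z'_i-Z_i=\Delta_i$. Consequently, whenever $\|\Delta\|^2\le\sigma$,
\[
\frac{d}{ds}\bar u(Z_s)=\sum_i\Delta_i\,\partial_i\bar u(Z_s)\le\tau\|\alpha(Z_s)\|_1+\sqrt\sigma\,\|\beta(Z_s)\|.
\]
When $\|\Delta\|^2>\sigma$ we use $\bar u(Z')-\bar u(Z)\le1$. Each $Z_s$ has density at most $1+\eta$, so
\[
\kappa\,\E[\bar u\bar\phi]=\E[\bar u(Z')-\bar u(Z)]\le13\eta\kappa V+(1+\eta)\big(\tau\,\E\|\alpha\|_1+\sqrt\sigma\,\E\|\beta\|\big).
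\]
Dividing by $\kappa$ and using Equations~(\ref{lower.eq}) and~(\ref{split.eq}), we get
\[
(1-13\eta)V\le\frac{(1+\eta)\,\E\|Dh\|^2}{(1-\eta)(1-2\eta)^2}+\frac{4\Lambda}{\eta}\,\E\big[\one_B\|Dh\|\big]+\Lambda\Pr[B]+\Lambda\,\NS_\kappa[f].
\]
The coefficient of $\E\|Dh\|^2$ is at most $1/(1-6\eta)$. Multiplying by $1-6\eta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
Let $J=\NS_t[f]/t$. For $\eta\le1/40$ we show that $V_\Lambda[f]\le(1+O(\eta))J$ for some $\Lambda=\Omega(\eta^{7/2}/\sqrt t)$. A function $g$ that attains $V_\Lambda[f]$ has $I[g]\le V_\Lambda[f]$ and $\dist(f,g)\le V_\Lambda[f]/\Lambda$. The theorem then follows on dividing $\eta$ by a constant.

We begin with the cube, where we claim that for all $0<t\le1/2$,
\begin{equation}\label{cube.eq}
V_\Lambda[f]\le c_\eta J,\qquad\mbox{where }\ \Lambda=\frac{\eta^{5/2}}{\sqrt t}\ \mbox{ and }\ c_\eta=\frac{1+6\eta}{1-20\eta}.
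\end{equation}
If $\Lambda<1$, then the constant function closest to $f$ gives $V_\Lambda[f]\le2\Var[f]\le J$, by Equation~(\ref{mono.eq}). Otherwise we apply Lemma~\ref{main.lem} with $h=N_tf$. We have $\E|f-h|=tJ$ and $h(1-h)\le|f-h|$. So Equation~(\ref{bessel.eq}) gives $\|Dh\|^2\le|f-h|/t$, and on $B$ it gives $\|Dh\|\le|f-h|/\sqrt{\eta t}$. The four terms in the lemma therefore satisfy
\[
\E\|Dh\|^2\le J,\qquad
\frac{4\Lambda}{\eta}\E\big[\one_B\|Dh\|\big]\le4\eta J,\qquad
\Lambda\Pr[B]\le\frac{\Lambda tJ}{\eta}\le\eta J,\qquad
\Lambda\,\NS_{\eta/\Lambda}[f]\le\eta J.
\]
The last bound uses Equation~(\ref{mono.eq}) and $\eta/\Lambda\ge t$. This proves Equation~(\ref{cube.eq}).

For a general product space we use the standard device of restricting to a random cube. Put $\Lambda'=\eta^{5/2}/\sqrt{2t}$ and $\Lambda=\eta\Lambda'/2$, and let $V=V_\Lambda[f]$, $v$ and $\phi$ be as in Lemma~\ref{flow.lem}. Draw two independent points from $\mu$. For $z\in\cube$, let $x^z$ take its $i$th coordinate from the first point if $z_i=1$, and from the second otherwise. Define
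\[
f'(z)=f(x^z),\qquad\phi'(z)=2\sum_iv\big(x^z,x^{z^{\oplus i}}\big).
\]
Then $\E\,\NS_{2t}[f']=\NS_t[f]$, and $\phi'$ is the divergence of a flow on the cube. For each $z$, given $x^z$, the summands of $\phi'(z)$ are independent and $\phi'(z)$ has mean $\phi(x^z)/2$. Hence
\[
\E[f'\phi']=V/2,\qquad\E[\phi'^2]\le\tfrac14\E[\phi^2]+4{\cal E}(v)\le3\Lambda V.
\]
Let $g'$ attain $V_{\Lambda'}[f']$. By Equation~(\ref{parts.eq}) and the inequality $|r|\le\Lambda'+r^2/(4\Lambda')$,
\[
\E_z[f'\phi']\le I[g']+\E_z\big[|f'-g'|\,|\phi'|\big]\le V_{\Lambda'}[f']+\frac{\E_z[\phi'^2]}{4\Lambda'}.
\]
Apply Equation~(\ref{cube.eq}) to $f'$ at noise rate $2t$, and average over the two points. This gives $V/2\le c_\eta J/2+3\eta V/8$, so $V\le(1+O(\eta))J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alg.thm}]
If $I[f]\le K$, then $\NS_t[f]\le tK$ by Equation~(\ref{mono.eq}). If $\NS_t[f]\le(1+2\gamma)tK$, then Theorem~\ref{main.thm} with parameter $\gamma$ gives a function $g$ with
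\[
I[g]\le(1+\gamma)(1+2\gamma)K\le(1+\eta)K
\qquad\mbox{and}\qquad
\dist(f,g)\le2C\gamma^{-7/2}K\sqrt t=\eps.
\]
So $I_\eps[f]>(1+\eta)K$ implies $\NS_t[f]>(1+2\gamma)tK$. The number of pairs on which $f$ differs is binomial with mean $M\cdot\NS_t[f]$. In either case, by the Chernoff bound, it falls on the wrong side of $(1+\gamma)tKM$ with probability at most $\exp(-\gamma^2tKM/3)\le\delta$. The number of queries is $2M$.
\end{proof}

\paragraph{Remark.}
The test gives an approximation algorithm that needs no value of $K$. Run it with $K=(1+\eta)^j$ and $\delta=\frac1{10(j+1)^2}$ for $j=0,1,2,\dots$, and output the first accepted value $\hat I$. If $I[f]\ge1$, then with probability at least $2/3$ we have $I_\eps[f]/(1+\eta)\le\hat I\le(1+\eta)I[f]$, and the number of queries is $\tilde O(I[f])\cdot\poly(1/\eta)/\eps^2$.

\section{Juntas and Fourier Tails}\label{junta.sec}

Theorem~\ref{main.thm} turns structure theorems for functions of small influence into structure theorems for noise stable functions. In general product spaces one can apply Hatami's theorem~\cite{Hat} to $g$. On the cube we get the following form of Bourgain's theorem.

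\begin{corollary}\label{junta.cor}
Let $0<t\le1/4$ and $0<\eps\le1$. If a Boolean function $f$ on the cube has $\NS_t[f]\le\eps\sqrt t$, then $f$ is $O(\eps)$-close to a function of $2^{O(1/\sqrt t)}$ variables.
\end{corollary}

\begin{proof}
By Theorem~\ref{main.thm} with $\eta=1$, $f$ is $C\eps$-close to a function $g$ with $I[g]\le2\eps/\sqrt t$. Apply Friedgut's theorem to $g$ with error $\eps$.
\end{proof}

For every small fixed $\eps$, the exponent has the right order. The address function with $d$ address bits and $2^d$ data bits has influence at most $d+1$, so it satisfies the hypothesis when $d+1\le\eps/\sqrt t$. Its distance from every function of $2^{d-1}$ variables is at least $1/4$.

Bourgain's theorem also holds under the weaker hypothesis of a small Fourier tail. A different choice of $h$ in Lemma~\ref{main.lem} handles this hypothesis, at the price of a logarithmic factor in the distance. (The junta theorem of~\cite{KKO} has no such factor.)

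\begin{thm}\label{tail.thm}
Let $k\ge1$, $0<W\le1/2$ and $0<\eta\le1$. If a Boolean function $f$ on the cube has $\sum_{|S|>k}\hat f(S)^2\le W$, then there is a Boolean function $g$ with
\[
I[g]\le(1+\eta)k\qquad\mbox{and}\qquad\dist(f,g)=O\big(\eta^{-4}\sqrt k\,W\log(1/W)\big).
\]
\end{thm}

\begin{proof}
Assume that $\eta\le1/40$. Put $r=\lceil\log_2(1/W)\rceil$ and $\theta=r\sqrt k\,W$. If $\theta>\eta^4$, we may take $g$ constant. Otherwise $\Lambda=\eta^4k/\theta$ is at least $1$, and as before it suffices to show that $V_\Lambda[f]\le(1+O(\eta))k$.

Define $h$ by $\hat h(S)=\omega(|S|/k)\hat f(S)$, where $\omega(y)=1-\big(\frac{y}{1+y}\big)^r$. For $y\ge0$ we have $0\le\omega(y)\le1$ and $y\,\omega(y)\le r$, and for $y\le1$ we have $1-\omega(y)\le W$. Since $\Var[f]\le1/4$, Parseval's identity gives
\[
\Pr[B]\le\frac{\E(f-h)^2}{\eta^2}\le\frac{2W}{\eta^2},\qquad
\E\|Dh\|^2\le k+4krW,\qquad
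\NS_{\eta/\Lambda}[f]\le\frac{\eta k}{\Lambda}+2W.
\]

We also need a pointwise bound on $\|Dh\|$. The Laguerre polynomials satisfy $|L_j(s)|\le e^{s/2}$ for $s\ge0$, and $\int_0^\infty e^{-(1+y)s}L_j(s)\,ds=y^j/(1+y)^{j+1}$ (see~\cite{Sze}). Summing over $0\le j<r$ gives $\omega(y)=\int_0^\infty e^{-sy}\nu(s)\,ds$ with $|\nu(s)|\le re^{-s/2}$. Thus $h=\int_0^\infty N_{t(s)}f\cdot\nu(s)\,ds$, where $1-2t(s)=e^{-s/k}$. By Equation~(\ref{bessel.eq}), $\|DN_{t(s)}f\|^2\le1/(e^{2s/k}-1)\le k/(2s)$. Hence $\|Dh\|\le r\sqrt{\pi k}$ everywhere. Lemma~\ref{main.lem} now gives
\[
(1-20\eta)V_\Lambda[f]\le k+4\sqrt k\,\theta+\eta k+O(\Lambda\theta/\eta^3)=(1+O(\eta))k.\qedhere
\]
\end{proof}

\section{A Lower Bound}\label{lb.sec}

We show that the query complexity must grow polynomially with $K$, however large an approximation factor is allowed. We partition the cube at random into cells whose total boundary is $O(K)$. In one distribution the function is constant on each cell, and in the other it is a random halfspace on each cell. To tell them apart, an algorithm has to cross a hyperplane without leaving its cell, and it can stay in the cell only by taking short steps. Random terms are used in a similar way in lower bounds for monotonicity testing~\cite{BB}.

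\begin{thm}\label{lb.thm}
Let $K$ be sufficiently large, let $K'\ge K$ be arbitrary, and let $n$ be sufficiently large in terms of both. An algorithm that distinguishes with probability $2/3$ between $I[f]\le K$ and $I_{1/4}[f]>K'$, for functions on the cube, must make $\Omega(\sqrt K/\log K)$ queries, even if it is adaptive.
\end{thm}

\begin{proof}
Let $k=K/40$ and $p=k/n$. Draw independent subcubes $C_1,C_2,\dots$. In each of them, every coordinate is independently fixed to $1$ with probability $p$, fixed to $-1$ with probability $p$, and left free otherwise. Given that $x\in C_j$, each coordinate is fixed independently with probability $p'=p/(1-p)$. Let the {\em index} $c(x)$ be the least $j$ with $x\in C_j$. With independent uniform bits $r_j$ and independent standard Gaussian vectors $z_j\in\R^n$, define
\[
f_0(x)=r_{c(x)},\qquad f_1(x)=\one[\langle z_{c(x)},x\rangle>0].
\]

The endpoints of an edge have different indices with probability $2p'/(1+p')$. So $\E\,I[f_0]\le np'\le2k$, and $I[f_0]\le K$ with probability at least $0.95$.

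Turning to $f_1$, choose $L=L(k)$ so that $C_1,\dots,C_L$ cover $99\%$ of the cube with probability at least $0.99$. With probability tending to $1$ as $n$ grows, these subcubes fix at most $n^{1/4}$ coordinates in total, and $\|z_j\|_\infty\le\log n$ and $\|z_j\|\ge\sqrt n/2$ for all $j\le L$. Assign values to these coordinates and to any $n^{1/4}$ others. If the assignment lies in one of $C_1,\dots,C_L$, then it determines the index, and by the Berry--Esseen theorem the restriction of $f_1$ has mean $1/2\pm o(1)$. Thus $f_1$ is $0.49$-far from every function of $n^{1/4}$ variables. By Friedgut's theorem, $I_{1/4}[f_1]>K'$ with probability at least $0.98$.

Fix a deterministic algorithm that makes $q\le\sqrt k$ queries, and reveal to it the index of each query as well. Let $x_j^*$ be its first query of index $j$. Consider the run in which every query of index $j$ is answered by $\one[\langle z_j,x_j^*\rangle>0]$. This run is distributed as a run on $f_0$. It coincides with the run on $f_1$ unless, for some query $y$ of some index $j$, the signs of $\langle z_j,y\rangle$ and $\langle z_j,x_j^*\rangle$ differ. We bound the probability of this event.

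Say that a coordinate has {\em moved} for $j$ if two queries of index $j$ differ on it, and let $d=3\ln k/p$. Given the history, a subcube $C_j$ whose index has appeared is conditioned on containing the queries of index $j$ and missing the queries of larger index. Under the first condition, its fixed coordinates form a $p'$-random subset of the coordinates that have not moved. The second condition is an increasing event of this subset. A query that would move more than $d$ new coordinates lies in $C_j$ only if the subset avoids them. By Harris's inequality this has probability at most $(1-p)^d\le k^{-3}$. So, except with probability $q^2k^{-3}$, every query of index $j$ is within Hamming distance $q_jd$ of $x_j^*$, where $q_j$ is the number of queries of index $j$.

Condition on a transcript with this property. Each $z_j$ whose index appears is conditioned only on the sign of $\langle z_j,x_j^*\rangle$, which at most doubles probabilities. Let $\theta_j=4\sqrt{q_jd\ln k}$. A change of sign requires either $|\langle z_j,x_j^*\rangle|\le\theta_j$, or $|\langle z_j,y-x_j^*\rangle|>\theta_j$ for some query $y$ of index $j$. The total probability is at most
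\[
2\sum_j\left(\frac{\theta_j}{\sqrt n}+\frac{2q_j}{k^2}\right)=O\left(\frac{q\log k}{\sqrt k}\right).
\]
A correct algorithm accepts $f_0$ and $f_1$ with probabilities that differ by more than $1/5$. Hence $q=\Omega(\sqrt K/\log K)$.
\end{proof}

\paragraph{Tightness of Theorem~\ref{main.thm}.}
For a dictator, $\NS_t[f]/t=1$, and every function within distance $O(\sqrt t)$ has influence at least $1-O(\sqrt t)$. So the factor $1+\eta$ cannot be replaced by a constant below $1$. For Majority, $\NS_t[f]=O(\sqrt t)$ for every $n$. As $n$ grows, its distance from every function of bounded influence tends to $1/2$, by Friedgut's theorem. So the denominator $\sqrt t$ cannot be replaced by any $\omega(\sqrt t)$, even if $I[g]$ is only required to be bounded by some function of $t$.

\end{document}
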